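# Quasi-Linear Circuits for Quantum Turing Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yao showed in 1993 that $T$ steps of a quantum Turing machine can be simulated by a quantum circuit of size $O(T^2)$. For classical machines, Pippenger and Fischer had obtained $O(T\log T)$. We close this gap up to one logarithmic factor: any quantum Turing machine with finitely many linear tapes is simulated exactly, with clean ancillas, by uniform circuits of size $O(T\log^2T)$. The construction takes its cue from the asynchronous token machine for ZX-diagrams. The heads form one token whose position is in superposition, and its branches advance at different speeds. We also show that exact step-by-step black-box simulations need quadratic size, and that tapes of dimension $d$ can be simulated in size $O(T^{2-1/d}\log^4T)$.

## 1 Introduction

Quantum computation has two founding models. In a *quantum Turing machine* [10, 5], the state, the tapes and the positions of the heads are all in superposition. In a *quantum circuit*, only the data is: the place where each gate acts is fixed in advance.

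The models are related by a theorem of Yao [18], which simulates $T$ steps of a one-tape machine by a circuit of size $O(T^2)$. Nishimura and Ozawa [14] gave polynomial bounds for several tapes. Molina and Watrous [13] made the depth linear and treated multidimensional tapes, but the size for one linear tape remained quadratic. To our knowledge, no subquadratic simulation was known, even for one tape.

The classical situation is much better. Building on Hennie and Stearns [11], Pippenger and Fischer [16] obtained circuits of size $O(T\log T)$. They keep the cells near the head in a hierarchy of buffers, and recentre the buffer of size $2^j$ about once every $2^j$ steps. This does not carry over to quantum machines, because the buffers remember where the head used to be. Two paths that reach the same configuration may leave them arranged differently, and then fail to interfere. Ambainis [1] met the same need for history-independent data structures in quantum walks.

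Token machines suggest a way out. In the Geometry of Interaction of quantum programs [8, 6], tokens have classical positions. Chardonnet, Valiron and Vilmart [7] gave a machine for ZX-diagrams in which positions are *superposed* and moves are *asynchronous*. Under balance conditions on paths and cycles, its result is independent of the order of the moves. They use it as a semantics, and do not consider Turing machines.

*We use this freedom of order to let each branch of a quantum Turing machine wait until the circuit is ready to move its data, while preserving all interference.*

The resulting bounds are as follows. Constants depend only on the machine.

| Storage | Earlier size | This paper |
|---|---|---|
| One linear tape | $O(T^2)$ [18, 13] | $O(T\log^2T)$ |
| Several linear tapes | polynomial, at least quadratic [14] | $O(T\log^2T)$ |
| Dimension $d\ge2$ | $O(T^{d+1})$ for one tape [13] | $O(T^{2-1/d}\log^4T)$ |

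Only $O(T)$ of our gates are non-classical. It follows that multitape quantum Turing machines and uniform circuits are equivalent up to polylogarithmic factors, and that there is a universal quantum Turing machine with polylogarithmic overhead.

Several ingredients come from earlier work. Confluence with superposed positions, and balance along cycles, are adapted from [7]. Our normal form is a variant of the localisation method of Yao and of Arrighi, Nesme and Werner [2, 13]. Buffers of doubling size come from [11, 16], and delays given by a potential are familiar from retiming [12]. The new ingredient is the schedule. We count left and right moves separately, and let these counters determine both the arrangement of the tape and the waiting times.

**Plan of the paper.** Section 2 presents the machines, their normal form, and the obstruction to step-by-step simulation. Section 3 introduces the token machine and derives the main result, Theorem 15. Section 4 treats multidimensional tapes. All proofs are given in the appendices.

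## 2 Quantum Turing Machines

### 2.1 Machines and Circuits

Fix $k$ tapes indexed by $\mathbb Z^d$, with one head each. The tapes are *linear* if $d=1$. The head positions form a vector $p\in\mathbb Z^K$, where $K=kd$, and we call its coordinates *axes*. Let $\Delta=\{-1,0,1\}^K$.

Let $Q$ be a finite set of states and $\Sigma$ a finite alphabet with a blank. A *configuration* is a triple $(q,p,x)$, where the tape contents $x$ have finitely many non-blank cells. We write $x(p)\in\Sigma^k$ for the scanned symbols, and $x[p\leftarrow a]$ for the result of replacing them by $a$.

**Definition 1 (Quantum Turing Machine).** A quantum Turing machine (QTM) is a family of complex amplitudes $\delta$ such that
$$U|q,p,x\rangle=\sum_{q'\in Q,\ a\in\Sigma^k,\ o\in\Delta}\delta\big(q,x(p);q',a,o\big)\,\big|q',\,p+o,\,x[p\leftarrow a]\big\rangle$$
satisfies $U^\dagger U=1$.

Heads may stay in place, and the state need not determine the last move.

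Tape contents are *$R$-bounded* if each tape has at most $2R+1$ non-blank cells, all in $[-R,R]^d$. A configuration is $R$-bounded if, in addition, its heads lie in this cube. Thus $U^T$ maps $T$-bounded configurations to superpositions of $2T$-bounded ones.

The *standard encoding* with bound $R$ writes $q$ and $p$ in binary, followed by the tapes. For $d=1$, a tape is the list of symbols in cells $-R,\dots,R$, with the blank written as zeros. For $d\geq2$, it is the sorted list of its non-blank cells with their coordinates, padded to $2R+1$ records.

We call NOT, CNOT and Toffoli the *classical gates*. All ancillas start and end in $|0\rangle$. We use two facts due to Bennett [4], where sizes include input and output bits.

* **(R1)** If $g$ has a Boolean circuit of size $s$, then $(z,y)\mapsto(z,y\oplus g(z))$ takes $O(s)$ classical gates.
* **(R2)** If $g$ is injective on a set of strings, and both $g$ and its inverse on the image have Boolean circuits of size $s$, then $z\mapsto g(z)$ can be performed in place on that set with $O(s)$ classical gates.

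### 2.2 Tape Programs

The condition $U^\dagger U=1$ is global. We first replace $U$ by operations that are individually unitary.

**Definition 2 (Tape Program).** A *tape program* has a finite control register, which contains a *direction bit* $b$, and a periodic sequence of instructions $(V_t,i_t)_{t\ge0}$. Instruction $t$ applies the unitary $V_t$ to the control and the scanned cells. It then adds $2b-1$ to the coordinate $p_{i_t}$.

Given a QTM $M$, define two maps on $\mathbb C^Q\otimes\mathbb C^{\Sigma^k}$, each of which adjoins a flag bit and an offset in $\Delta$:
$$B_0|q,a\rangle=|0,0,q,a\rangle,\qquad B_1|q,a\rangle=\sum_{q',a',o}\delta(q,a;q',a',o)\,|1,o,q',a'\rangle .$$
Restricting $U$ to a fixed position and fixed unscanned cells shows that $B_1$ is an isometry. Its range is orthogonal to that of $B_0$. Hence
$$G=1-(B_0-B_1)(B_0-B_1)^\dagger$$
is a reflection. We extend $G$ by the identity to unused bit strings, and write $G_M$ for its controlled version. This gate acts on a constant number of qubits.

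**Proposition 3 (Normal Form).** Write each position uniquely as $p=y+o$, with $y\in3\mathbb Z^K$ and $o\in\Delta$. Represent $(q,p,x)$ by storing $q$ and $o$ in the control, placing the heads at $2y$, and storing cell $z$ of each tape in cell $2z$. The other cells are blank and the other control bits are $0$. There is a tape program, one period of which acts as $U$ in this representation. Each $V_t$ is a product of copies of $G$ and permutations of the basis of the control. ∎

### 2.3 The Cost of Synchronicity

The Pippenger–Fischer simulation executes step $t$ at one predetermined place in the circuit, and treats the transition rule as a black box. An exact quantum simulation of this kind cannot be small.

Consider a circular tape of $L$ qubits, with $L\geq3$ odd, and a control reduced to $b$. Let $S$ be the move $p\mapsto p+2b-1$. For a two-qubit operator $V$, let $V^\sharp$ be its action on $b$ and the scanned cell. A *synchronous simulation* of $T$ steps consists of unitary circuits $C_0,\dots,C_T$ and isometric encodings $\iota,\iota'$ such that
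$$C_TV_TC_{T-1}\cdots C_1V_1C_0\,\iota=\iota'\,SV_T^\sharp\cdots SV_1^\sharp$$
for all two-qubit unitaries $V_1,\dots,V_T$. On the left, these act on two designated qubits.

**Proposition 4 (Synchronous Lower Bound).** In a synchronous simulation, each of $C_1,\dots,C_{T-1}$ acts on at least $L-1$ qubits. With gates of bounded arity and $L\geq T$, the size is therefore $\Omega(T^2)$. ∎

This proposition is not used below. It explains why we allow the number of steps already executed to be in superposition.

## 3 A Token Machine for Tape Programs

Fix a tape program, a number $n$ of instructions to execute, and an even integer $m\ge2$. Initial configurations are $m$-bounded and have even head coordinates. Put
$$N=n+m,\qquad h=\lfloor\log_2N\rfloor+1,\qquad \kappa=\lceil\log_2h\rceil,\qquad R=2KN .$$
For $a\ge1$, let $\nu(a)$ be the largest $j$ such that $2^j$ divides $a$. The binary digit of *rank* $j$ is the one of weight $2^j$.

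### 3.1 Firing and Hopping Rules

We unfold the program into a diagram. Its nodes record how many moves were made in each direction along each axis.

**Definition 5 (Diagram of a Program).** For $0\le t\le n$, let $m_i(t)=m+\#\{s<t: i_s=i\}$. A *node of level $t$* is a family $c=(c_{i,b})$ of $2K$ nonnegative integers, called *counters*, such that
$$c_{i,0}+c_{i,1}=m_i(t)\quad\text{for every axis }i.$$
Its *position* is given by $p_i(c)=c_{i,1}-c_{i,0}$. If $t<n$, then for each $b\in\{0,1\}$ a *wire* labelled $b$ leads from $c$ to the node obtained by incrementing $c_{i_t,b}$.

The level of $c$ is $t(c)=\sum c_{i,b}-Km$, and every counter is at most $N<2^h$.

The counters reveal nothing about the path taken. Indeed, $c\mapsto p(c)$ is a bijection from the nodes of level $t$ to the positions with $|p_i|\le m_i(t)$ and $p_i\equiv m_i(t)\pmod 2$ for all $i$.

**Definition 6 (Tokens and Events).** A *token* is a basis vector $|c,\gamma,x\rangle$, where $c$ is a node, $\gamma$ a value of the control and $x$ the tape contents. A *token state* is a linear combination of tokens. There are two kinds of *events*.

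* The *firing* $F_c$, for $t(c)<n$, applies $V_{t(c)}$ to the control and to the cells at $p(c)$ in the tokens at $c$.
* The *hop* $J_w$, for a wire $w:c\to c'$ labelled $b$, exchanges $|c,\gamma,x\rangle$ and $|c',\gamma,x\rangle$ whenever $\gamma$ has direction bit $b$.

Each event fixes all other tokens, and is unitary.

### 3.2 Confluence and Balanced Delays

Order the events by the transitive closure of $F_c\prec J_w\prec F_{c'}$, for all wires $w:c\to c'$. The second relation is omitted if $c'$ has level $n$. A *run* applies every event once, in an order that extends $\prec$.

**Proposition 7 (Confluence).** All runs define the same operator. When nodes are identified with their positions, this operator maps any token state of level $0$ to the result of the $n$ instructions, at level $n$. ∎

We now choose a run that a circuit can follow cheaply. Raising a counter to $a$ changes only its digits of rank at most $\nu(a)$. This will cost about $2^{\nu(a)}$ gates, so we make the token wait accordingly.

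**Definition 8 (Schedule).** Set
$$\lambda(a)=2^{\max(\nu(a)-\kappa,\,0)},\qquad \varphi(a)=\sum_{a'=1}^{a}\lambda(a'),\qquad \tau(c)=1+\sum_{i,b}\varphi(c_{i,b}).$$
A wire $w$ that raises a counter to $a$ has *delay* $\lambda(w)=\lambda(a)$.

**Proposition 9 (Balanced Delays).**

1. Every wire $w:c\to c'$ satisfies $\tau(c')-\tau(c)=\lambda(w)$.
2. Every node satisfies $1\le\tau(c)\le R$.
3. The function $\tau$ has Boolean circuits of size $O(h^2)$. ∎

By the first item, the signed sum of the delays around any cycle of the diagram is zero. Branches that have to interfere at a node therefore accumulate the same delay.

**Example 10.** For illustration, take one axis, $\kappa=0$, and counters starting at zero. The moves right, right, left have delays $1,2,1$. The moves left, right, right have delays $1,1,2$. After two units of time the branches have completed different numbers of moves. After four units they are together again.

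For a wire $w:c\to c'$, the interval $[\tau(c),\tau(c'))$ contains exactly one multiple of $\lambda(w)$. Call it $\eta(w)$. For $\theta=1,\dots,R$, *tick* $\theta$ applies all $F_c$ with $\tau(c)=\theta$, and then all $J_w$ with $\eta(w)=\theta$.

**Lemma 11 (Structure of a Tick).** Ticks $1,\dots,R$ form a run. The hops of tick $\theta$ act as an involution $\pi_\theta$ on the pairs $(c,b)$. This involution takes $O(h^2)$ classical gates, and changes no counter digit of rank greater than
$$j_\theta=\min\big(h-1,\ \kappa+\nu(\theta)\big).\qquad\text{∎}$$

High digits thus change only at rare ticks, and these ticks are the same in all branches.

### 3.3 From Tokens to Circuits

It remains to store the tapes so that changing low digits is cheap.

**Definition 12 (Layout).** A *layout* with costs $s_0,\dots,s_{h-1}$ is a family of binary encodings $\mathrm{enc}_j(c,x)$ of the $R$-bounded contents $x$, for $0\le j\le h$, with the following properties.

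* **(L1)** $\mathrm{enc}_h$ is the standard encoding, and $\mathrm{enc}_j$ depends on $c$ only through the counter digits of rank at least $j$.
* **(L2)** A circuit $\Lambda_j$ of $s_j$ classical gates maps $|c,\mathrm{enc}_{j+1}(c,x)\rangle$ to $|c,\mathrm{enc}_j(c,x)\rangle$.
* **(L3)** In $\mathrm{enc}_0(c,x)$, the symbols $x(p(c))$ occupy fixed bits. The other bits do not depend on these symbols.

Encodings are padded with zeros to a common length.

**Proposition 13 (Compilation).** Given a layout, the $n$ instructions can be executed exactly on the standard encoding of any superposition of initial configurations. The circuit uses $O(N)$ controlled gates $V_t$ and
$$O\Big(Nh^2+Nh\sum_{j<h}2^{-j}s_j\Big)$$
classical gates. ∎

On a linear tape, the digitwise difference of the two counters is an expansion of the position with digits $-1,0,1$. We bring the scanned cell to the origin one digit at a time. For instance, five right moves and three left moves give the position $2=4-2$. A shift by $-4$, followed by a shift by $2$ inside a smaller window, brings this cell to $0$.

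**Lemma 14 (Linear Layout).** For $d=1$ there is a layout on $O(N)$ bits with $s_j=O(2^j)$. ∎

**Theorem 15 (Quasi-Linear Simulation).** Let $M$ be a QTM with linear tapes. For every $T\ge2$ there is a circuit $C_T$ such that
$$C_T\,|\psi\rangle|0\rangle=(U^T|\psi\rangle)\,|0\rangle$$
for every superposition $\psi$ of $T$-bounded configurations, in the standard encoding with bound $2T$. The circuit acts on $O(T)$ qubits. It consists of $O(T)$ gates $G_M$ and $O(T\log^2T)$ classical gates, and a deterministic multitape machine can print it in time $T\log^{O(1)}T$. ∎

### 3.4 Equivalence of the Two Models

Since $G_M$ occurs only $O(T)$ times, passing to a fixed gate set is cheap.

**Corollary 16 (Fixed Gate Set).** Up to a global phase, the circuit of Theorem 15 can be approximated within $\varepsilon\in(0,1)$ in operator norm by $O(T\log^2T+T\log(1/\varepsilon))$ Hadamard, CNOT and $\pi/8$ gates. ∎

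The converse simulation is Pippenger's method for evaluating circuits on tapes [15], applied to qubits.

**Proposition 17 (From Circuits to Machines).** Fix a finite gate set. Suppose that a deterministic multitape machine, given a word $z$, prints in $s\geq2$ steps a circuit on at most $s$ qubits. Then a QTM with linear tapes, given $z$ and a state of these qubits, applies the circuit in $s\log^{O(1)}s$ steps. It is *oblivious*: its head positions depend only on $z$ and the time. The rest of the machine ends in a basis state that depends only on $z$. ∎

**Corollary 18 (Oblivious and Universal Machines).**

1. Every QTM with linear tapes has an oblivious QTM that, given $T$ and an encoded state $\psi$ as in Theorem 15, produces $U^T\psi$ exactly in $T\log^{O(1)}T$ steps.
2. A single oblivious QTM, given also $\varepsilon$ and the description of any such machine $M$ with algebraic amplitudes, produces $U^T\psi$ within $\varepsilon$, up to a global phase, in $O_M(T\log^{O(1)}(T/\varepsilon))$ steps. ∎

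## 4 Extension to Multidimensional Tapes

The normal form and the results of Section 3 up to Proposition 13 hold in every dimension. Only the layout has to change.

A window of side $2^j$ now has about $2^{jd}$ cells, whereas only $O(N)$ cells are non-blank. We therefore keep a cube of side about $N^{1/d}$ as an array, and leave the other cells in the sorted list.

**Lemma 19 (Multidimensional Layout).** Let $d\ge2$ and $\ell=\lfloor(\log_2N)/d\rfloor$. There is a layout with $s_j=O(2^{jd})$ for $j<\ell$, with $s_\ell=O(N\log^3N)$, and with $s_j=0$ for $j>\ell$. ∎

**Theorem 20 (Multidimensional Simulation).** Let $M$ be a QTM with tapes of dimension $d\ge2$. Then $U^T$ can be applied exactly to superpositions of $T$-bounded configurations, with clean ancillas, by $O(T)$ gates $G_M$ and $O(T^{2-1/d}\log^4T)$ classical gates. ∎

The exponent $2-1/d$ is the one obtained for classical machines in [16].

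## 5 Conclusion and Future Work

For linear tapes, superposed head positions cost only a polylogarithmic factor in circuit size. The simulation reorders commuting events, so it introduces no error and leaves no trace of the paths followed.

Our bound remains one factor $\log T$ above the classical one, and we do not know whether this factor can be removed. We have also not shown that the linear depth of [13] can be attained together with quasi-linear size.

## A Proofs of Section 2

**Proof of Proposition 3.** Adjoin a flag $f$ to the machine, and put $E_f\psi=|f\rangle\otimes\psi$. For a *colour* $r\in(\mathbb Z/3)^K$, let $P_r$ project onto the configurations with $p\equiv r\pmod3$. Define
$$X_r=1-(E_0-E_1U)\,P_r\,(E_0-E_1U)^\dagger .$$
If $\psi$ is in the range of $P_r$, then $X_rE_0\psi=E_1U\psi$. If $\psi$ is in the range of $P_{r'}$ with $r'\ne r$, then $X_r$ fixes both $E_0\psi$ and $E_1U\psi$, because $U^\dagger U=1$. Hence applying each $X_r$ once, in any order, maps $E_0\psi$ to $E_1U\psi$ for every $\psi$. Flipping the flag then completes one step of the machine.

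We implement $X_r$ in the *representation of colour $r$*. It is defined as in the statement, with $p=y+o$ and $y\equiv r\pmod 3$. In this representation, applying $B_0$ to the state and scanned cells of $|q,y,x\rangle$ gives $E_0|q,y,x\rangle$. Applying $B_1$ gives $E_1U|q,y,x\rangle$. So $X_r$ is exactly $G$, acting on the control $(f,o,q)$ and the scanned cells.

To pass from colour $r$ to $r+e_i$, where $e_i$ is a unit vector, first permute $o_i$ by $1\mapsto0\mapsto-1\mapsto1$. To preserve $p=y+o$, we must then decrease $y_i$ by $2$ if the new $o_i$ is $1$, and increase it by $1$ otherwise. The heads of the program are at $2y$, so this takes four moves along axis $i$: $(-,-,-,-)$ in the first case and $(+,+,+,-)$ in the second. Before each move we add the required function of $o_i$ to $b$ modulo $2$. After the move we add it again, which restores $b=0$.

Fix a closed walk from colour $0$ that visits all colours by steps $e_i$. Follow it, applying $G$ at the first visit of each colour, and then flip the flag. Finish with one move with $b=1$ and one with $b=0$ along the same axis, so that the period ends with a move and with $b=0$. Grouping the gates between consecutive moves gives the instructions. ∎

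**Proof of Proposition 4.** Put $Z_t=C_{t-1}\cdots C_0\,\iota\,S^{-(t-1)}$, which is an isometry. Take $V_t=V$ and all other gates equal to $1$. The simulation identity becomes
$$C_T\cdots C_t\,VZ_t=\iota'S^{T-t+1}V^\sharp .$$
Comparison with the case $V=1$ gives $VZ_t=Z_tV^\sharp$. For $t<T$, the same identity at $t+1$, with $Z_{t+1}=C_tZ_tS^{-1}$, gives
$$(C_t^\dagger VC_t)\,Z_t=Z_t\,(S^{-1}V^\sharp S).$$
By linearity, both identities hold for every two-qubit matrix $V$.

Let $I$ consist of the two designated qubits and the qubits on which $C_t$ acts. Let $\mathcal A$ be the set of operators $Y$ such that $Z_tY=\widehat YZ_t$ for some $\widehat Y$ supported on $I$. This is an algebra. Since $Y=Z_t^\dagger\widehat YZ_t$, its dimension is at most $4^{|I|}$. It contains every $V^\sharp$ and every $S^{-1}V^\sharp S$.

Let $\sigma$ be the shift $p\mapsto p+1$. We have
$$S^{-1}\,|0\rangle\langle1|_b\,S=|0\rangle\langle1|_b\otimes\sigma^2 .$$
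As $\mathcal A$ contains all operators on $b$, it contains $\sigma^2$. As $L$ is odd, it contains every power of $\sigma$. Conjugating the operators on the scanned cell by these powers gives the operators on the cell at each offset from the head. Together with the operators on $b$, they generate a full matrix algebra on $L+1$ qubits. Therefore $|I|\ge L+1$. ∎

## B Proofs of Section 3

**Proof of Proposition 7.** Let $H_{c,b}$ be the span of the tokens at $c$ with direction bit $b$. The firing $F_c$ preserves $H_{c,0}\oplus H_{c,1}$ and is the identity on its orthogonal complement. The same holds for a hop along $w:c\to c'$ labelled $b$, with the subspace $H_{c,b}\oplus H_{c',b}$. Events whose subspaces are orthogonal commute.

Two distinct events have non-orthogonal subspaces in only two cases.

* One is $F_c$ and the other is a hop along a wire incident to $c$.
* They are hops with the same label and a common endpoint. A node has at most one incoming and one outgoing wire of each label, so one wire enters the node that the other leaves.

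In both cases the events are comparable. Hence incomparable events commute. Any two linear extensions of a finite partial order are related by exchanges of adjacent incomparable elements, so all runs agree.

Now consider the run that, for $t=0,\dots,n-1$, fires all nodes of level $t$ and then hops along all wires leaving them. On a state of level $t$, the firings apply $V_t$. The hops then send every token to level $t+1$ and add $2b-1$ to $p_{i_t}(c)$. Since $c\mapsto p(c)$ is injective on each level, this is instruction $t$. ∎

**Proof of Proposition 9.** The first item is the identity $\varphi(a)-\varphi(a-1)=\lambda(a)$. For the others, note that
$$\lambda(a)=1+\sum_{\kappa<j\le\nu(a)}2^{j-\kappa-1}.$$
Summing gives, for $a<2^h$,
$$\varphi(a)=a+\sum_{\kappa<j<h}2^{j-\kappa-1}\Big\lfloor\frac a{2^j}\Big\rfloor\le a+\frac{ha}{2^{\kappa+1}}\le\frac{3a}2 .$$
The counters of a node sum to at most $KN$, and $KN\geq2$. Hence $\tau(c)\le1+\frac32KN\le R$. The same formula computes $\tau$ with $O(h)$ additions of $O(h)$-bit integers. ∎

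**Proof of Lemma 11.** Give $F_c$ the time $\tau(c)$, and $J_w$ the time $\eta(w)+\frac12$. For $w:c\to c'$ we have
$$\tau(c)<\eta(w)+\tfrac12<\tau(c').$$
So time increases strictly along $\prec$. By Proposition 9, every event occurs in one of the ticks $1,\dots,R$. The ticks therefore form a run.

Events with equal times are incomparable, so their subspaces are orthogonal. In particular, the hops of one tick are disjoint transpositions of pairs $(c,b)$.

To compute $\pi_\theta(c,b)$, first compute $t(c)$ and its residue modulo the period. These determine the incoming and outgoing wires of $c$ labelled $b$, when they exist. For such a wire $w:c_1\to c_2$, the difference $\tau(c_2)-\tau(c_1)=\lambda(w)$ is a power of two. Thus $\eta(w)=\theta$ exactly when
$$\tau(c_1)\le\theta<\tau(c_2)\qquad\text{and}\qquad\tau(c_2)-\tau(c_1)\le2^{\nu(\theta)} .$$
If one of the two wires passes this test, replace $c$ by its other endpoint. Otherwise keep $c$. This is a Boolean circuit of size $O(h^2)$, and (R2) applies because $\pi_\theta$ is its own inverse.

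Finally, suppose that $\pi_\theta$ changes a counter between $a-1$ and $a$. Then $\lambda(a)$ divides $\theta$, so $\nu(a)\le\kappa+\nu(\theta)$. Also $\nu(a)\le h-1$. The digits of $a-1$ and $a$ agree above rank $\nu(a)$, which proves the last claim. ∎

**Proof of Proposition 13.** A tick changes at most one cell per tape in each token, and this cell lies in $[-N,N]^d$. Throughout the run, each tape therefore has at most $2m+1+R\le2R+1$ non-blank cells. All contents that occur are $R$-bounded, so the layout applies to them.

Replace the initial position by its node of level $0$, using (R2). Then apply $\Lambda_{h-1},\dots,\Lambda_0$. A token $|c,\gamma,x\rangle$ is now represented by $|c,\gamma,\mathrm{enc}_0(c,x)\rangle$. We implement each tick $\theta$ in this representation.

*Firings.* For each residue $r$ modulo the period, use (R1) to compute the bit
$$[\,\tau(c)=\theta,\ \ t(c)<n,\ \ t(c)\equiv r\,].$$
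Controlled on it, apply $V_r$ to the control register and the fixed bits of (L3). Then uncompute the bit, which is possible because $c$ is unchanged. By (L3), this performs the firings of the tick. It uses $O(h^2)$ classical gates and $O(1)$ controlled gates $V_r$.

*Hops.* Put $j=j_\theta$. Apply $\Lambda_0^{-1},\dots,\Lambda_j^{-1}$, so that the tapes are stored as $\mathrm{enc}_{j+1}(c,x)$. Apply $\pi_\theta$, which replaces $c$ by some $c'$. By Lemma 11 and (L1),
$$\mathrm{enc}_{j+1}(c,x)=\mathrm{enc}_{j+1}(c',x).$$
Applying $\Lambda_j,\dots,\Lambda_0$ therefore gives $|c',\gamma,\mathrm{enc}_0(c',x)\rangle$, as required.

By Lemma 11 and Proposition 7, after tick $R$ the token state is the result of the program, at level $n$. Apply $\Lambda_0^{-1},\dots,\Lambda_{h-1}^{-1}$, and replace the node by its position using (R2). All ancillas are now zero.

It remains to count the gates. Apart from the circuits $\Lambda_j^{\pm1}$, we used $O(Nh^2)$ classical gates and $O(N)$ controlled program gates. The circuit $\Lambda_j$ and its inverse occur at tick $\theta$ only if $\nu(\theta)\ge j-\kappa$. There are at most $R\,2^{\kappa-j}$ such ticks. Including the uses at the start and the end, they occur $O(Nh\,2^{-j})$ times, since $2^\kappa<2h$ and $2^j\le N$. Summing over $j$ gives the bound. ∎

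**Proof of Lemma 14.** We treat each tape separately. Let $u_j$ and $v_j$ be the digits of its counters $c_{i,1}$ and $c_{i,0}$. Put
$$W_j=\{z\in\mathbb Z:|z|<2^{j+1}\},\qquad r_j=\sum_{j'<j}(u_{j'}-v_{j'})2^{j'} .$$
For $j<h$ we have $W_j\subseteq[-R,R]$. Let $\Lambda_j$ rotate the symbols stored at the locations of $W_j$ cyclically by $-(u_j-v_j)2^j$. Define $\mathrm{enc}_j$ by applying $\Lambda_{h-1},\dots,\Lambda_j$ to the standard encoding. Then (L1) holds.

The circuit $\Lambda_j$ is one fixed rotation controlled by $u_j$, followed by its inverse controlled by $v_j$. Each is a product of fewer than $|W_j|$ controlled swaps of symbols. This gives (L2) with $s_j=O(2^j)$.

We claim that in $\mathrm{enc}_j$ the scanned symbol is at location $r_j$. This holds for $j=h$, since $r_h=p_i(c)$. For $j<h$, both $r_{j+1}$ and $r_j=r_{j+1}-(u_j-v_j)2^j$ lie in $W_j$. So $\Lambda_j$ carries the first location to the second, and the claim follows by induction.

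Thus $\mathrm{enc}_0$ permutes the symbols in a way that depends only on $c$, and places the scanned symbol at $r_0=0$. This is (L3). ∎

**Proof of Theorem 15.** Take the program of Proposition 3. Let $n$ be $T$ times its period, and let $m=2T+2$. Then $N=O(T)$. The representation of a $T$-bounded configuration is $m$-bounded and has even head coordinates.

Passing to this representation inserts blank cells, which are ancillas. It also replaces $p$ by $(2y,o)$, which takes $O(\log^2T)$ gates by (R2). Apply Proposition 13 with the layout of Lemma 14, for which $\sum_j2^{-j}s_j=O(h)$. The result represents $U^T\psi$, which is supported on $2T$-bounded configurations. We convert it back in the same way, and the inserted cells are blank again.

Each controlled $V_t$ takes $O(1)$ gates $G_M$ and $O(1)$ classical gates. This gives the stated gate counts. Work ancillas are reused, so there are $O(N+h^2)=O(T)$ qubits. The circuit is listed by loops over ticks, ranks and locations, and each gate is computed from $O(\log T)$-bit indices in polylogarithmic time. ∎

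**Proof of Corollary 16.** The classical gates have exact constant-size circuits over the given set. The gate $G_M$ is a product of $O(1)$ CNOT and one-qubit gates. Every one-qubit gate can be approximated within $\varepsilon'$, up to a phase, by $O(\log(1/\varepsilon'))$ Hadamard and $\pi/8$ gates [17]. Take $\varepsilon'$ to be a small constant times $\varepsilon/T$, and add up the errors. ∎

**Proof of Proposition 17.** Consider a deterministic multitape machine with an additional qubit in each cell and a constant number of qubits in its control. It may swap scanned qubits with control qubits, and apply gates to the control qubits. Its classical behaviour never depends on the qubits. Such a machine can move *records*, each made of an $O(\log s)$-bit label and a qubit, leaving $|0\rangle$ behind. In particular, it can merge-sort them.

The machine first prints the circuit and labels the qubits. To execute a list of $r>1$ gates on the $O(r)$ records they touch, it proceeds as follows.

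1. By sorting labels, select the records touched by the first half of the list.
2. Move these records, with that half of the list, to the top of a stack, and execute it recursively.
3. Merge the records back, and repeat for the second half.

A single gate is executed in the control. The running time satisfies
$$E(r)\le E(\lceil r/2\rceil)+E(\lfloor r/2\rfloor)+O(r\log^2s),$$
so it is $O(s\log^3s)$. An initial selection of the touched records and a final sort by label fit within this bound.

To obtain a QTM, include the vector of head moves in the new state. Add a history tape whose head always moves right, and write on it the old classical state and the scanned classical symbols at each step. When the history cell is blank, the local transition is injective on classical data and unitary on the qubits. It therefore extends to a unitary on the state and the scanned cells.

A step now consists of this unitary followed by a move determined by the new state, so Definition 1 is satisfied. The whole classical part, including the head positions and the history, depends only on $z$ and the time. ∎

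**Proof of Corollary 18.** For the first item, apply Proposition 17 to the circuits of Theorem 15.

For the second, use the Solovay–Kitaev algorithm [9]. For a fixed gate with algebraic entries, it computes an $\varepsilon'$-approximation up to a phase, over the gate set of Corollary 16, with length and time $\log^{O(1)}(1/\varepsilon')$. Apply it to $G_M$, with $\varepsilon'$ a small constant times $\varepsilon/T$. The rest of the construction is effective in the description of $M$. Hence one deterministic machine prints all the resulting circuits over one gate set, and Proposition 17 applies. ∎

## C Proofs of Section 4

**Proof of Lemma 19.** We again treat each tape separately. The counter digits of its $d$ axes form vectors $u_j,v_j\in\{0,1\}^d$. Put
$$z=\sum_{\ell\le j<h}(u_j-v_j)2^j,\qquad D=\{y\in\mathbb Z^d:\|y\|_\infty<2^\ell\}.$$
The cube $D$ has $O(N)$ cells, and the head lies in $z+D$.

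For $j>\ell$, let $\mathrm{enc}_j$ be the standard encoding. Let $\mathrm{enc}_\ell$ consist of the array of symbols in $z+D$, indexed by $D$, and the sorted, padded list of the non-blank cells outside $z+D$. It depends on $c$ only through digits of rank at least $\ell$.

The conversion between these two encodings has small Boolean circuits in both directions.

* *From the list.* Add a placeholder record for each cell of $z+D$. Sort by coordinates, placing a true record before a placeholder with the same coordinates. Give each placeholder the symbol of its predecessor if their coordinates agree, and the blank otherwise. Replace the true records inside the cube by padding. A second sort separates the placeholders, in array order, from the remaining list.
* *To the list.* Turn each non-blank entry of the array into a record, and each blank entry into padding. Sort these together with the list, with padding last, and keep the first $2R+1$ records.

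Batcher's network [3] sorts $O(N)$ records with $O(N\log^2N)$ comparators, each of size $O(\log N)$. By (R2), we obtain $\Lambda_\ell$ with $s_\ell=O(N\log^3N)$.

For $j<\ell$, let $\Lambda_j$ rotate the subarray $W_j^d\subseteq D$ by the vector $-(u_j-v_j)2^j$, one axis at a time. This costs $O(2^{jd})$ gates and preserves (L1). The induction of Lemma 14, applied to each axis, shows that the scanned symbol ends at the origin of the array. The list contains only cells outside $z+D$, so it does not depend on that symbol. Hence (L3) holds. ∎

**Proof of Theorem 20.** Proceed as for Theorem 15. The change of representation now doubles the coordinates in the lists and adjusts the padding. It preserves the order of the records, so it takes $O(T\log T)$ classical gates. For the layout of Lemma 19,
$$\sum_{j<h}2^{-j}s_j=O\Big(\sum_{j<\ell}2^{j(d-1)}+2^{-\ell}N\log^3N\Big)=O\big(N^{1-1/d}\log^3N\big).$$
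Proposition 13 then gives $O(T)$ gates $G_M$ and $O(T^{2-1/d}\log^4T)$ classical gates. ∎
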